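# The diameter of polytopes in fixed dimension: an exponential factor is necessary

Claude

*Autonomous unpublished manuscript*

**Abstract.** Larman proved in 1970 that a $d$-polytope with $n$ facets has graph diameter at most $2^{d-3}n$. We show that this is optimal up to the constant in the exponent. For every large $d$ and all sufficiently large $n$, there are $d$-polytopes with $n$ facets and diameter $2^{\Omega(d)}n$. Thus the Hirsch bound fails by a factor exponential in the dimension.

## 1. Introduction

Let $H(n,d)$ be the largest graph diameter of a convex $d$-polytope with $n$ facets. The Hirsch conjecture asserted that $H(n,d)\le n-d$. For fixed $d\ge2$ the function $H(n,d)$ has order $n$, and the basic question is how the coefficient depends on $d$.

**Upper bounds.** Larman [La] proved $H(n,d)\le 2^{d-3}n$ for $d\ge3$, and Barnette [Ba] improved this by a factor $2/3$. The coefficient has remained of order $2^d$ since then. For smaller $n$, the Kalai–Kleitman bound $n^{\log_2d+2}$ [KK] is better; see [LGY] for a recent refinement.

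**Lower bounds.** Klee and Walkup [KW] disproved the Hirsch bound for unbounded polyhedra. Santos [S1] disproved it for polytopes using a 5-dimensional prismatoid, and obtained diameter $(1+\varepsilon)n$ in a fixed dimension. Santos, Stephen and Thomas [SST] showed that 4-dimensional prismatoids cannot give counterexamples in this way. Matschke, Santos and Weibel [MSW] exceeded the Hirsch bound by 5%.

Even for the abstraction by connected layer families [EHRR], Hähnle conjectured the bound $d(n-1)$; see [S2].

In 2026 OpenAI reported polytopes whose diameter grows faster than every fixed power of the number of facets. I know that work only through its description in [CW], and nothing here depends on it. The reported statement shows that the coefficient of $n$ is not bounded by a polynomial in $d$, but it does not give an exponential lower bound.

We determine the order of growth.

**Theorem 1.** *For every sufficiently large $d$ there is $n_0(d)$ such that*
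$$H(n,d)\ \ge\ 2^{d/10^9}\,n\qquad\text{for all } n\ge n_0(d).$$
*Hence $H(n,d)=2^{\Theta(d)}n$ when $n$ is large in terms of $d$.*

The upper bound $2^{d-1}n$ holds for all connected layer families [EHRR]. So the same order $2^{\Theta(d)}n$ is the answer for polyhedra, simplicial spheres, normal complexes and connected layer families. The theorem also gives linear programs in $d$ variables on which, from a suitable starting vertex, every pivot rule needs $2^{\Omega(d)}n$ steps.

By the Kalai–Kleitman bound, a ratio $2^{\Omega(d)}$ requires $n\ge 2^{\Omega(d/\log d)}$. Our $n_0(d)$ is much larger still, so Theorem 1 does not itself give diameters superpolynomial in $n$. The constant $10^{-9}$ has not been optimized.

**Method.** We introduce *chains*, a quantitative relative of connected layer families. Section 3 turns a long chain of small linear rank into a polytope of large diameter and small dimension. Section 4 multiplies the length per element of a chain by $25/24$ while adding only a constant to its rank.

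The interval property behind chains comes from [EHRR]. Overlaying subdivisions is in the spirit of the pairs of maps in [S1, SST] and of deformed products [AZ]. Our use of minimal points of unions of orthants resembles Scarf's primitive sets [Sc]. The proof of the lower bound uses only elementary polyhedral theory.

## 2. Chains

Inequalities between vectors are coordinatewise, and $p\vee q$ is the coordinatewise maximum. Fix $k\ge2$. *Colours* are residues modulo $k$, and the colour of an integer is its residue.

**Definition.** Let $V$ be a finite set whose elements are coloured, and let $K\ge2$. A *$K$-chain of length $D$ on $V$* is a sequence $L_1,\dots,L_D$ of finite nonempty subsets of $\mathbb R_{\ge0}^V$ such that:

- **(C1)** For $1<t<D$, $p\in L_{t-1}$ and $q\in L_{t+1}$, there is $r\in L_t$ with $Kr\le p\vee q$.
- **(C2)** Every $p\in L_t$ vanishes at some element of colour $t$.

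The *rank* of the chain is the dimension of the span of $\bigcup_tL_t$. We call $(N,D,e,s)$ *attainable* if some coloured set of size $N$ carries, for every $K\geq 2$, a $K$-chain of length $D$ and rank at most $e$ whose vectors have at most $s$ zero coordinates each.

For example, $(k,k,k,1)$ is attainable. Take $V=\{1,\dots,k\}$ and $L_t=\{p_t\}$, where $p_t(t)=0$ and $p_t(i)=K^{|t-i|}$ for $i\ne t$.

**Proposition 2 (realization).** *Let $(N,D,e,s)$ be attainable, with $k\mid D$, $D\ge3k$ and $k\ge4s+2$. There are $d\le 2e+4k+1$ and $C$ such that, for every integer $m\ge1$, some $d$-polytope has at most $12Nm+C$ facets and diameter at least $m(D/k-2)$.*

**Proposition 3 (amplification).** *Let $(N,D,e,s)$ be attainable, with $k\mid D$, and let $M>\max(N,250)$ be prime. Then*
$$(240MN,\ 250MD,\ e+3\cdot10^6,\ s+240)$$
*is attainable.*

**Proof of Theorem 1.** Let $u=\lfloor d/(7\cdot10^6)\rfloor\ge1$ and $k=960u+6$. Apply Proposition 3 to $(k,k,k,1)$, $u$ times. This gives attainable parameters with
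$$D/N=(25/24)^u,\qquad e=k+3\cdot10^6u,\qquad s=1+240u .$$
Here $k=4s+2$, $D\ge4k$ and $2e+4k+1\le d$, so Proposition 2 applies.

Taking a prism adds one dimension and two facets. Truncating a vertex adds one facet. Neither operation decreases the diameter. Letting $m\to\infty$, we get
$$\liminf_{n\to\infty}\frac{H(n,d)}n\ \ge\ \frac{D/k-2}{12N}\ \ge\ \frac{(25/24)^u}{24(960u+6)}.$$
Since $\log_2(25/24)>0.05$, this exceeds $2^{d/10^9}$ for large $d$. ∎

The next two sections are independent, and each has its own local notation.

## 3. From chains to polytopes

We prove Proposition 2. First we build a polyhedron with a time coordinate whose coloured inequalities follow the chain. It needs many additional *helper* inequalities. We then replace each coloured inequality by $O(m)$ inequalities, and each helper by a number independent of $m$. The helpers become negligible as $m\to\infty$.

### 3.1 A system with a time coordinate

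Fix a 3-chain with the given parameters. Let $E_0\subseteq\mathbb R^V$ be spanned by its vectors and by the indicator vectors of the colour classes. Put
$$E=E_0\times E_0\subseteq\mathbb R^{V\sqcup V},\qquad Q_t=\operatorname{conv}(L_t\times L_t)+\{y\in E:y\ge0\}.$$
Then $\dim E\le 2(e+k)$. Write $\mathbf 1_c\in E$ for the indicator of colour $c$ in $V\sqcup V$.

The polyhedron $Q_t$ is the product of two copies of a pointed polyhedron whose vertices lie in $L_t$. In a face of dimension at most one, one factor is a vertex. So (C2) gives:

> **(1)** Every point on a face of $Q_t$ of dimension at most one has a zero coordinate of colour $t$.

For $a\in\mathbb R_{\ge0}^{V\sqcup V}$, let $h_t(a)=\min\{\langle a,p\rangle:p\in L_t\times L_t\}$, and put $h_0=h_{D+1}=+\infty$. By (C1), $3h_t\le h_{t-1}+h_{t+1}$. Thus $h_t(a)$ is convex in $t$, and strictly so where it is positive.

The polyhedron $Q_t$ is the intersection of $E$ with $\operatorname{conv}(L_t\times L_t)+\mathbb R_{\ge0}^{V\sqcup V}$. Hence there is a finite set $\mathcal N_t$ of nonnegative vectors $a$ with $h_t(a)=1$ such that
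$$Q_t=\{y\in E:\ y\ge0,\ \langle a,y\rangle\ge1\text{ for all }a\in\mathcal N_t\}.$$
For each $t$ and $a\in\mathcal N_t$, choose numbers $\lambda^\pm=\lambda^\pm(t,a)$ with
$$h_t(a)-h_{t-1}(a)<\lambda^-<\lambda^+<h_{t+1}(a)-h_t(a).$$
For a small $\delta>0$, let $\Sigma_0$ be the following system in $\xi=(y,\tau)\in E\times\mathbb R$:

- the *coloured* inequalities $y_v\ge0$, each having the colour of $v$;
- the bounds $1\le\tau\le D$;
- for each $t$ and $a\in\mathcal N_t$, the two *helpers* $\langle a,y+\delta\mathbf 1_t\rangle\ge1+\lambda^\pm(\tau-t)$.

The *period* of such a helper is $[t-1,t]$ for $\lambda^-$, and $[t,t+1]$ for $\lambda^+$.

**Lemma 4.** *For small $\delta$, the following hold at every solution of $\Sigma_0$.*

1. *A tight helper has $\tau$ in its period.*
2. *If $\tau=t$ is an integer, at most $2s$ coloured inequalities are tight. Moreover, the tight inequalities other than the coloured ones of colour $t$ have rank at most $\dim E-1$.*

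*Proof.* By convexity of $h_t$ in $t$, each $(p,t)$ with $p\in L_t\times L_t$ is a solution. Conversely, a solution with $\tau=t$ has $y+\delta\mathbf 1_t\in Q_t$.

Consider a helper coming from $a\in\mathcal N_t$. Its slack is at most $\delta\|a\|_1$ at some solution with $\tau=t$. At every solution with $\tau=t+1$, its slack is at least
$$h_{t+1}(a)-1-\lambda^+-\delta\|a\|_1,$$
which exceeds $\delta\|a\|_1$ for small $\delta$. By convexity of the solution set, the helper is never tight for $\tau\ge t+1$. Likewise it is never tight for $\tau\le t-1$. The $\lambda^+$ helper is strictly stronger than the $\lambda^-$ helper for $\tau>t$, and strictly weaker for $\tau<t$. This proves part 1.

Now let $\tau=t$ and $y'=y+\delta\mathbf 1_t\in Q_t$. For every set $S$ of $2s+1$ coordinates we have $h_t(\mathbf 1_S)>0$. So for small $\delta$, the vector $y$ cannot vanish on $S$.

All tight helpers come from $\mathcal N_t$. They and the tight coloured inequalities of colours other than $t$ give valid inequalities for $Q_t$ that are tight at $y'$. Since $y'$ has no zero of colour $t$, statement (1) shows that their restrictions to $E$ have rank at most $\dim E-2$. Including $\tau$ raises the rank by at most one. ∎

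Consider systems that differ from $\Sigma_0$ only in their constant terms. Call such a system *good* if every set $I$ of inequalities that are simultaneously tight at a solution has these properties:

- **(G1)** The linear parts of the members of $I$ are independent.
- **(G2)** The periods of the helpers in $I$ have a common point. If both $[t-1,t]$ and $[t,t+1]$ occur, and $I$ has no inequality of colour $t$, then $|I|\le\dim E-1$.
- **(G3)** If the solution has $\tau=t\in\{1,\dots,D\}$, then $I$ has at most $2s$ coloured members, and the period of each helper in $I$ contains $t$.

For a finite system of linear equations and weak inequalities, the set of constant terms for which it is solvable is closed. So if $I$ is tight at a solution of a system close enough to $\Sigma_0$, it is also tight at a solution of $\Sigma_0$. The same holds with the extra equation $\tau=t$.

Generic constant terms give (G1), and this persists under small changes. By Lemma 4, we can therefore fix a system $\Sigma$ close to $\Sigma_0$ such that **all systems sufficiently close to $\Sigma$ are good**. Write its inequalities as $\sigma_F(\xi)\ge0$. The system $\Sigma$ does not depend on $m$.

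### 3.2 Three convex functions on a plane

Let $\Pi=\{x\in\mathbb R^3:x_1+x_2+x_3=0\}$. Write $x_{(1)}\ge x_{(2)}$ for the two largest coordinates of $x$, and put
$$f(x)=\min(m,\ x_{(1)}-x_{(2)}),\qquad \phi_0(x)=x_{(1)},\qquad \phi_1(x)=\phi_0\big(x-(m,0,-m)\big).$$
For $\nu\in\{0,1\}$, the convex function $\phi_\nu$ subdivides $\Pi$ into an apex, three rays and three sectors. Call $x$ *far* if $\|x\|_\infty\ge3m$. Then:

> **(2)** At the apex of $\phi_\nu$, and at every far point of its rays, $f=\nu m$.

This is clear for $\nu=0$. A far point on a ray of $\phi_1$ is $(m,0,-m)+\theta(\mathbf e_i+\mathbf e_j-2\mathbf e_l)$ with $\theta\ge m$ and $\{i,j,l\}=\{1,2,3\}$. Its two largest coordinates are $x_i$ and $x_j$, and they differ by at least $m$.

The third convex function is
$$g(x)=\max_{i\ne j,\ 0\le r\le m}\Big(x_i+\frac1{2m}\sum_{l=r+1}^{m}(l-x_i+x_j)\Big).$$
It is a maximum of $6(m+1)$ affine functions. For fixed $r$, the coefficients of $x_i$ and $x_j$ are nonnegative, and the first is at least the second. So the expression is largest when $(x_i,x_j)=(x_{(1)},x_{(2)})$.

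It follows that $0\le g-\phi_0\le m$, and that a piece with index $r$ attains the maximum only where $r\le f\le r+1$. If $g$ is affine on a segment, one piece attains the maximum along the whole segment. Hence:

> **(3)** On a segment where $g$ is affine, $f$ varies by at most 1.

### 3.3 The polytope

Let $u_c=(\mathbf 1_c,0)\in E\times\mathbb R$, and let $\beta_{F,c}\ge0$ be the derivative of $\sigma_F$ in the direction $u_c$. If $F$ is not a helper, then $\beta_{F,c}=1$ when $F$ has colour $c$, and $\beta_{F,c}=0$ otherwise.

The *$c$-label* of a helper with period $[t,t+1]$ is the parity $\nu\in\{0,1\}$ of the number of integers of colour $c$ in $[1,t]$. For a helper $F$ with $c$-label $\nu$, put $\phi_{F,c}=\phi_\nu$. For all other $F$, put $\phi_{F,c}=g$.

From now on, $x_c\in\Pi$ denotes a separate variable for each colour $c$. Let $P$ be the set of points $z=(\xi,(x_c)_c)\in E\times\mathbb R\times\Pi^k$ satisfying
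$$\sigma_F(\xi)\ \ge\ \varepsilon\sum_c\beta_{F,c}\,\phi_{F,c}(x_c)\qquad\text{for all }F.\tag{4}$$

A coloured inequality gives at most $6(m+1)$ linear inequalities, and a helper gives at most $3^k$. So $P$ is a polyhedron with at most $12Nm+O(1)$ facets, where the $O(1)$ is independent of $m$.

Taking $y$ to be a large constant vector gives interior points of $P$ with any $\tau\in[2,D-1]$. In particular,
$$\dim P=\dim E+1+2k\le2e+4k+1.$$

For fixed $(x_c)$, substitute $\xi'=\xi-\varepsilon\sum_c\phi_0(x_c)u_c$. This does not change $\tau$. It turns (4) into a perturbation of $\Sigma$, and since $|\phi_{F,c}-\phi_0|\le m$, the perturbation tends to zero with $\varepsilon$, uniformly in $(x_c)$. Fix $\varepsilon>0$ so small that all these systems are good. Then the set $I(z)$ of inequalities (4) that are tight at $z\in P$ always satisfies (G1)–(G3).

Let $\Phi(z)$ be the smallest face of $P$ containing $z$. Let $X_c(z)\subseteq\Pi$ be the space of directions along which all $\phi_{F,c}$ with $F\in I(z)$ and $\beta_{F,c}>0$ are affine near $x_c$.

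A direction $(\dot\xi,(\dot x_c))$ is parallel to $\Phi(z)$ exactly when $I(z)$ stays tight under small moves both ways. This means that $\dot x_c\in X_c(z)$ for each $c$, and that one linear equation holds for each $F\in I(z)$. By (G1), these equations can be solved for $\dot\xi$ whatever the $\dot x_c$ are. Therefore
$$\dim\Phi(z)=\dim E+1-|I(z)|+\sum_c\dim X_c(z),\tag{5}$$
and $x_c$ is constant on $\Phi(z)$ if and only if $X_c(z)=0$.

Let $\ell(z)=\sum_vy_v$. The coloured inequalities, together with $g(x)\ge\|x\|_\infty/2$, show that
$$P_R=P\cap\{\ell\le R\}$$
is bounded for every $R$. Choose $R$ so large that:

- every vertex of $P$ has $\ell<R$;
- $P_R$ has interior points with $\tau=2$ and with $\tau=D-1$;
- whenever $x_c$ is nonconstant on an unbounded edge of $P$, it is far at the point of that edge with $\ell=R$.

A vertex $z$ of $P_R$ is either a vertex of $P$ or the point with $\ell=R$ on an unbounded edge. Consequently:

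> **(6)** If $z$ is a vertex of $P_R$, then $\dim\Phi(z)\le1$. If also $X_c(z)\ne0$, then $x_c(z)$ is far.

### 3.4 Distances

Write $f_c(z)=f(x_c(z))$.

**Lemma 5.** *Let $zz'$ be an edge of $P_R$, let $I$ be the set of inequalities (4) that are tight along it, and let $c$ be a colour. Then $|f_c(z)-f_c(z')|\le1$. If $I$ has no inequality of colour $c$, and all its helpers have $c$-label $\nu$, then $f_c(z)=f_c(z')=\nu m$.*

*Proof.* Let $w$ be the midpoint of the edge, so that $I=I(w)$. We have $\dim\Phi(w)\le2$. If equality holds, the edge lies in $\{\ell=R\}$, and then $\dim\Phi(z)=\dim\Phi(z')=1$.

If $I$ has an inequality of colour $c$, then $g(x_c)$ is affine along the edge, and (3) applies. Assume from now on that it has none.

Some helper $F\in I$ has $\beta_{F,c}>0$. Otherwise $X_c(w)=\Pi$, and all linear parts in $I$ annihilate $u_c$. Then $|I|\le\dim E$, and (5) gives $\dim\Phi(w)\ge3$.

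Suppose both $c$-labels occur in $I$. By (G2), the periods are $[t-1,t]$ and $[t,t+1]$ for some $t$ of colour $c$, and $|I|\le\dim E-1$. Now (5) forces $X_c(w)=0$, so $x_c$ is constant on the edge.

Suppose finally that only the label $\nu$ occurs. We show that $f_c(z)=\nu m$; the argument for $z'$ is the same. By (2), it is enough to show that $x_c(z)$ is the apex of $\phi_\nu$ or a far point on one of its rays. There are three cases.

- If $X_c(w)=0$, then $x_c$ is the apex along the whole edge.
- If $I(z)=I$, then $X_c(z)$ is determined by $\phi_\nu$ alone, and the claim follows from (5) and (6).
- Otherwise $X_c(w)\ne0$ and $I(z)\supsetneq I$. By (G1) and (5), we get $|I|=\dim E$, $\dim X_c(w)=1$, $\dim\Phi(w)=2$, and $X_{c'}(w)=0$ for all $c'\ne c$. Thus $x_c(w)$ is on a ray. Since $\phi_\nu(x_c)$ is affine along the edge, $x_c(z)$ is on the same closed ray. Also $\dim\Phi(z)=1$, $|I(z)|=\dim E+1$, and the other $x_{c'}$ are constant on $\Phi(z)\subseteq\Phi(w)$. So (5) gives $X_c(z)\ne0$, and $x_c(z)$ is far by (6). ∎

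**Proof of Proposition 2.** Take any edge path in $P_R$ from a vertex minimizing $\tau$ to a vertex maximizing $\tau$. For $q=1,\dots,D/k-1$, consider the first edge of the path that meets $\{\tau=qk\}$, and let $z_q$ be its first endpoint. The $z_q$ occur in order along the path.

By (G3), at most $2s$ colours have an inequality that is tight along this edge. Also by (G3), every helper tight along it has $c$-label $q\bmod2$ for each colour $c\ne0$. Lemma 5 therefore gives
$$f_c(z_q)=m\cdot(q\bmod2)$$
for all but at most $2s$ of the $k-1$ nonzero colours.

Since $k-1>4s$, some colour $c$ has $|f_c(z_{q+1})-f_c(z_q)|=m$. By Lemma 5, the path has at least $m$ edges between $z_q$ and $z_{q+1}$. Its length is therefore at least $m(D/k-2)$. ∎

## 4. Amplifying a chain

We prove Proposition 3. Fix a large $K$ and a $K$-chain $L_1,\dots,L_D$ on $V=\{1,\dots,N\}$ with the given parameters. Scale it so that all entries are at most 1. Note that $N\ge k\ge2$ by (C2).

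We use 240 *blocks*, each of size $MN$, during 250 *rounds*, each of length $MD$. When a block is used, it is cut in a new way into $M$ copies of $V$, and the given chain is run on these copies in turn.

The difficulty is that, by (C1), a coordinate that can vanish at two times must be able to vanish at all times in between. Condition (C2) must hold for those intermediate vectors too. So in each round every living block has a *server*, another block that supplies the required zero.

### 4.1 The schedule

The blocks are $A_1,\dots,A_{100}$, $B_1,\dots,B_{10}$, $C_1,\dots,C_{10}$, and a primed copy of each. Define four classes, indexed modulo 4:
$$\mathcal A_0=\{A_1,\dots,A_{50}\},\qquad \mathcal A_2=\{A_{51},\dots,A_{100}\},$$
$$\mathcal A_1=\{A'_1,\dots,A'_{50}\},\qquad \mathcal A_3=\{A'_{51},\dots,A'_{100}\}.$$

- **Round $j=10(p-1)+q$, for $1\le p,q\le10$.** The blocks alive are $A_1,\dots,A_j$, $B_p$ and $C_1,\dots,C_{10}$. The block $B_p$ serves $A_j$, and $C_q$ serves $B_p$. The block $A_j$ serves $A_1,\dots,A_{j-1}$ and $C_1,\dots,C_{10}$.
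- **Round $100+j$, for $1\le j\le50$.** The blocks alive are those of the four classes. For each $\kappa$, the $j$-th block of $\mathcal A_{\kappa+1}$ serves all blocks of $\mathcal A_\kappa$.
- **Round $251-j$, for $1\le j\le100$.** This is round $j$ with all blocks primed.

Two blocks *meet* in a round if one serves the other. By inspection:

- each block is alive during an interval of rounds, and has exactly one server in each of them;
- each block serves in at least one and at most ten rounds;
- any two blocks meet in at most one round.

For distinct blocks $Y,W$, define
$$\Lambda(Y,W)=\begin{cases}2&\text{if $Y$ is some $C_q$ or $C'_q$},\\ 4&\text{if $Y$ is some $B_p$ or $B'_p$},\\ 6+2r&\text{if } Y\in\mathcal A_\kappa,\ W\in\mathcal A_{\kappa+r},\ 0\le r\le3,\\ 6&\text{otherwise.}\end{cases}$$

Each block is a copy of $V\times\mathbb Z_M$, and $V'$ is the disjoint union of the blocks. An element $w=(i,\alpha)$ has *type* $i(w)=i$ and inherits the colour of $i$. For $1\le j\le250$, put
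$$g_j(w)=(\alpha-ji)\bmod M\in\{0,\dots,M-1\}.$$

If $Y$ serves in round $j$, the level sets of $g_j$ in $Y$ are its *$j$-lines*. A *line* of $Y$ is a $j$-line for some such $j$. Each line is identified with $V$ by type. Distinct lines share at most one element, because $M$ is a prime greater than $N$ and $250$.

The times are $1,\dots,T$, where $T=250MD$. Split them in order into 250 rounds. Split each round in order into $M$ *runs* of length $D$, numbered $0,\dots,M-1$. The $j$-line $\{g_j=g\}$ is *running* during run $g$ of round $j$. Let $t_j(w)$ be the first time of run $g_j(w)$ of round $j$.

### 4.2 Rules

A *rule* is a sequence $U_1,\dots,U_T\subseteq\mathbb R_{\ge0}^{V'}$, each a nonempty finite union of orthants $\{y\ge u\}$, such that
$$y\in U_{t-1}\cap U_{t+1}\ \Longrightarrow\ y/K\in U_t .$$
An intersection of rules is a rule. The sets of minimal points of a rule are finite and nonempty, and they satisfy (C1).

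Such a sequence of sets is certainly a rule if it is *relaxing*, meaning $y\in U_{t-1}\Rightarrow y/K\in U_t$. The same holds if it is *tightening*, meaning $y\in U_{t+1}\Rightarrow y/K\in U_t$.

Put $\omega=K^T$ and $\Omega=\omega^{1000}$. Define the thresholds
$$a_t(w)=\omega^{900-3j}K^{t_j(w)-t}\quad(t\text{ in round }j),\qquad b_{j,t}(w)=\omega^{900-3j}K^{t-t_j(w)}\quad(\text{all }j,t).$$
They all lie in $[\omega^{100},\omega^{900}]$, and $Ka_t\le a_{t-1}$.

For a vector $y$ and a block $Y$, let
$$\mu(Y)=\min_{w\in Y}y_w,\qquad S_t(Y)=\{w\in Y:y_w<a_t(w)\}.$$
If $Y$ serves in round $j$, its *signal* for that round is
$$z_j(Y)=\min\{\mu(W)/\Omega^{\Lambda(Y,W)-1}:\ Y\text{ serves }W\text{ in round }j\}.$$

At time $t$ we impose three **global conditions**.

- **(R1)** $\mu(Y)\ge\Omega^{13}K^{T-t}$ if $Y$ is not yet alive, and $\mu(Y)\ge\Omega^{13}K^t$ if $Y$ is no longer alive.
- **(R2)** If distinct blocks $Y,W$ do not meet in the current round, then
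$$\mu(W)\ge\Omega^{\Lambda(Y,W)}\eta\quad\text{or}\quad\mu(Y)\ge\Omega^{\Lambda(W,Y)}\eta .$$
Here $\eta=\eta(Y,W)$ is $K^{T-t}$ if they meet in a later round, and $K^t$ otherwise.
- **(R3)** At most one block has two or more coordinates smaller than $K^t$.

Each block $Y$ also has its **own conditions**. The last three are imposed at all times $t$, for every round $j$ in which $Y$ serves.

- **(O1)** $S_t(Y)$ is contained in a line of $Y$.
- **(O2$_j$)** Either $z_j(Y)\ge\omega K^{T-t}$, or $S_t(Y)$ is empty, or $S_t(Y)$ lies in a $j$-line whose run begins at or before $t$.
- **(O3$_j$)** Either $z_j(Y)\ge K^t$, or $y\ge b_{j,t}$ on all $j$-lines whose run ends before $t$.
- **(O4$_j$)** For every $j$-line $G$, we have $y\in J_t^G\cup\bigcup_{v\in G}X_t^{G,v}$.

The sets in (O4$_j$) are as follows. If $t$ is the $\tau$-th time of the run of $G$, then $J^G_t$ consists of the $y$ with $y|_G\ge p$ for some $p\in L_\tau$. If $t$ is at distance $r\ge1$ from that run, then $J_t^G$ consists of the $y$ with $y|_G\ge\omega K^r$.

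For $v\in G$, let $\theta_v(t)=\min\{y_v:y\in J_t^G\}$, and choose a time $t_v=t_{G,v}$ that minimizes $\theta_v$. The set $X_t^{G,v}$, which exempts the coordinate $v$, is defined by
$$z_j(Y)\ge K^{|t-t_v|}\qquad\text{and}\qquad y_w\ge\omega^3K^{|t-t_v|}\ \text{ for all }w\in G\setminus\{v\}.$$

**Lemma 6.** *These conditions together form a rule.*

*Proof.* Each condition defines a nonempty finite union of orthants. Conditions (O1) and (O2$_j$) are relaxing, and (R3) and (O3$_j$) are tightening. Each instance of (R1) or (R2) is the intersection of a relaxing sequence and a tightening one.

It remains to treat (O4$_j$) for one line $G$, which we drop from the notation. The sequence $J_t$ is a rule. Indeed, it is relaxing up to the first time of the run, it is tightening from the last time on, and in between (C1) applies. Hence
$$K\theta_v(t)\le\max(\theta_v(t-1),\theta_v(t+1)).$$
Induction outwards from $t_v$ gives
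$$K\theta_v(t)\le\theta_v(t-1)\quad(1<t<t_v),\qquad K\theta_v(t)\le\theta_v(t+1)\quad(t_v<t<T).$$

Let $y$ satisfy the condition at times $t-1$ and $t+1$. If $y\in J_{t-1}\cap J_{t+1}$, then $y/K\in J_t$. If $y\in X^v_{t-1}$ with $t\le t_v$, or $y\in X^v_{t+1}$ with $t\ge t_v$, then $y/K\in X_t^v$.

Up to reversing time, the remaining case is that $y\in X^v_{t+1}$ with $t<t_v$, and $y$ lies in $J_{t-1}$ or in some $X^{v'}_{t-1}$ with $v'\ne v$. Either way $y_v\ge K\theta_v(t)$. All other coordinates in $G$ are at least $\omega^3\ge K\omega^2$. The minimal points of $J_t$ have entries at most $\omega^2$, so $y/K$ dominates one that attains $\theta_v(t)$. Thus $y/K\in J_t$. ∎

### 4.3 The minimal points

Fix a time $t$. Suppose it lies in round $j$ and is the $\tau$-th time of its run. Call $y$ *feasible* if it satisfies all the conditions at time $t$.

Call a block $Y$ *high* if $\mu(Y)\ge\Omega$. Call it *active* if it has at least two coordinates smaller than $K^t$.

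If $Y$ serves in round $j$, a *service vector* on $Y$ is a vector that equals a member of $L_\tau$ on the running line and equals $a_t\vee b_{j,t}$ elsewhere. Such a block is *honest* if $y|_Y$ dominates a service vector, and *dishonest* otherwise.

We record four direct consequences of the definitions.

**(F1)** A high block satisfies its own conditions, whatever its signals are. If it serves in round $j$, it is honest.

**(F2)** Suppose $y\ge a_t$ on $Y\setminus G$, for a line $G$ of $Y$. Then (O1) holds, and (O4) holds for all lines disjoint from $G$. If moreover $z_{j'}(Y)\ge\omega K^{T-t}$, then (O2$_{j'}$) and (O3$_{j'}$) hold, and (O4$_{j'}$) holds for every $j'$-line other than $G$. For the last claim, exempt the point where that line meets $G$.

**(F3)** An honest block satisfies (O1) and (O2$_j$)–(O4$_j$), whatever its signals are.

**(F4)** Let $y$ be feasible, and let $Y$ serve in round $j$. If $z_j(Y)<K^t$, then $y\ge a_t\vee b_{j,t}$ on $Y$ off the running line. If $z_j(Y)<1$, then $Y$ is honest.

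To check (F4), note that (O3$_j$) gives $y\ge b_{j,t}\ge a_t$ on the finished $j$-lines. Condition (O2$_j$) gives $y\ge a_t\ge b_{j,t}$ on the $j$-lines that have not begun. If $z_j(Y)<1$, no coordinate of the running line can be exempt.

**Lemma 7.** *Let $y$ be a minimal feasible point, and let $Y$ be a block. If $Y$ is high, then $y$ is constant on $Y$. Otherwise there are a line $G$ of $Y$ and a function $F\in\{a_t,\ a_t\vee b_{j,t}\}$ such that $y=F$ on $Y\setminus G$ and the following hold.*

- *If $Y$ is active, then $G$ is running and $y|_G\in L_\tau$.*
- *If $Y$ is not active, there are $v\in G$ and $\gamma\in[2,\omega^4]$ with $y=\gamma$ on $G\setminus\{v\}$ and $y_v\le\gamma$.*

*Proof.* If $Y$ is high, replacing $y|_Y$ by the constant $\mu(Y)$ preserves feasibility, and the claim follows.

Suppose $Y$ is not high. Then $Y$ is alive and fails its side of every instance of (R2). Every signal that involves $\mu(Y)$ is less than 1, and so fails every condition on signals. Hence lowering $y|_Y$ preserves feasibility as long as (R3) and the own conditions of $Y$ continue to hold. Moreover, (R2) gives $z_{j'}(Y)\ge\Omega$ for every round $j'\ne j$ in which $Y$ serves.

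Choose $G$ and $F$ as follows.

1. If $Y$ does not serve in round $j$, or $z_j(Y)\ge\omega K^{T-t}$, take any line $G\supseteq S_t(Y)$ and $F=a_t$.
2. If $K^t\le z_j(Y)<\omega K^{T-t}$, take a $j$-line $G\supseteq S_t(Y)$ whose run has begun, and $F=a_t$.
3. If $z_j(Y)<K^t$, take the running line and $F=a_t\vee b_{j,t}$.

In each case $y\ge F$ on $Y\setminus G$, using (F4) in case 3.

Choose an orthant in condition (O4) for $G$ that contains $y$, and let $u$ be its lower bound on $G$. Then $u$ is one of the following:

- a member of $L_\tau$, in which case $G$ is running;
- a constant in $[\omega,\omega^2]$;
- zero at one point, and a constant in $[\omega^3,\omega^4]$ elsewhere.

If $Y$ is active, only the first is possible, and we put $u'=u$. Otherwise choose $v_0\in G$ with $y\ge K^t$ on $G\setminus\{v_0\}$, and put $u'=u\vee K^t\mathbf 1_{G\setminus\{v_0\}}$.

Replace $y|_Y$ by the vector that equals $F$ off $G$ and $u'$ on $G$. This increases no coordinate and preserves (R3). The own conditions of $Y$ hold by (F2) and by the choice of $G$, $F$ and $u$. By minimality the replacement changes nothing, so $y|_Y$ has the stated form. ∎

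**Lemma 8.** *Every minimal feasible point has exactly one active block.*

*Proof.* By (R3) there is at most one. Suppose a minimal feasible $y$ has none. We will find a block $Z$ serving in round $j$ such that:

- **(a)** $Z$ and its current server are both honest;
- **(b)** $\mu(W)\ge\Omega^{\Lambda(Z,W)}\eta(Z,W)$ for every $W\ne Z$ that does not meet $Z$ in round $j$.

Given such a $Z$, lower $y|_Z$ to a service vector. This is a strict decrease, since $Z$ becomes active. We check that the result is feasible.

Conditions (R1)–(R3) hold because $Z$ is alive, (b) holds, and no other block is active. By (b), the signals of $Z$ for rounds other than $j$ are at least $\Omega$. So the own conditions of $Z$ hold by (F2) and (F3).

The conditions of another block $W$ for a round $j'$ are affected only if $W$ serves $Z$ in that round. If $j'=j$, then $W$ is honest and (F3) applies. If $j'\ne j$, then $W$ is high by (b), and (F1) applies. So the result is feasible, contradicting minimality.

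It remains to find $Z$. The inequality in (b) follows from $\mu(W)\ge\Omega^{\Lambda(Z,W)+1}$. In particular, (R1) gives it for all blocks that are not alive. By (F1) and (F4):

> **(7)** A dishonest block $Y$ is not high, and $\mu(W)\ge\Omega^{\Lambda(Y,W)-1}$ for each $W$ that it currently serves. In particular, each such $W$ is high.

**The first and last hundred rounds.** Let $A,B,C$ be the three current servers, so that $B$ serves $A$, $C$ serves $B$, and $A$ serves every other living block. By (7) and (F1), at most one of the three is dishonest. In each case below, (a) is then immediate. Let $W$ range over the living blocks other than $A,B,C$.

- If $A$ is dishonest, then $\mu(W)\ge\Omega^5$ by (7). Take $Z=B$, for which $\Lambda(B,W)=4$.
- If $B$ is dishonest, it is not high, so (R2) gives $\mu(W)\ge\Omega^4$. Take $Z=C$, for which $\Lambda(C,W)=2$.
- If $A$ and $B$ are honest, take $Z=A$. It meets every other living block.

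**The middle fifty rounds.** Let $Z_\kappa$ be the block of $\mathcal A_\kappa$ that is currently serving. A block $Y\in\mathcal A_\kappa\setminus\{Z_\kappa\}$ meets all of $\mathcal A_{\kappa-1}$ in one and the same round. So $\eta(Y,W)$ has a common value $\eta_Y$ for all $W\in\mathcal A_{\kappa-1}$. Call such a $Y$ *needy* if $\mu(Y)<\Omega^8\eta_Y$. Call $Z_\kappa$ *needy* if it is dishonest.

Suppose some $Y\in\mathcal A_\kappa$ is needy. Then $\mu(Y)<\Omega^9$. Apply (R2) to the pairs $\{Y,W\}$, except that for $Y=Z_\kappa$ and $W\in\mathcal A_{\kappa+3}$ we use (7). This gives:

| $W$ lies in | lower bound for $\mu(W)$ | $\Lambda(Z_{\kappa+1},W)$ |
|---|---|---|
| $\mathcal A_{\kappa+1}\setminus\{Z_{\kappa+1}\}$ | $\Omega^{8}$ | 6 |
| $\mathcal A_{\kappa+2}$ | $\Omega^{10}$ | 8 |
| $\mathcal A_{\kappa+3}$ | $\Omega^{11}$ | 10 |

Take $Z=Z_{\kappa+1}$. It currently meets all of $\mathcal A_\kappa$, so the table proves (b). It is honest, since otherwise (7) would give $\mu(Y)\ge\Omega^{11}$. Its server $Z_{\kappa+2}$ is high, and hence honest. This proves (a).

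Suppose finally that no block is needy. Then all four $Z_\kappa$ are honest. For every pair in $\mathcal A_0\times\mathcal A_2$, both thresholds in (R2) equal $\Omega^{10}K^t$. So all blocks in one of these two classes have $\mu\ge\Omega^{10}K^t$. Call that class $\mathcal A_{\kappa+2}$, and take $Z=Z_\kappa$.

Then (b) holds on $\mathcal A_{\kappa+2}$ by this choice. It holds on $\mathcal A_\kappa\setminus\{Z_\kappa\}$ and on $\mathcal A_{\kappa+1}\setminus\{Z_{\kappa+1}\}$ because those blocks are not needy. All other living blocks currently meet $Z$. ∎

Since $t\equiv\tau\pmod k$, Lemmas 6–8 show that the minimal feasible points form a $K$-chain of length $250MD$ on $V'$. Each of them has at most $s$ zeros in its active block and at most one zero in every other block.

### 4.4 Reducing the rank

We finish by changing these vectors, by factors independent of $K$, so that they lie in a space of small dimension.

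Let $y$ be a minimal feasible point at time $t$. Let $p\in L_\tau$ be its restriction to the running line of its active block. For a block $Y$ that is not high, take $G$, $F$ and, where relevant, $v$ and $\gamma$ from Lemma 7. Write $G=\{g_{j'}=g\}$. Let $\tilde F=a_t$ if $F=a_t$, and $\tilde F=a_t+b_{j,t}$ otherwise.

Define $\tilde y(w)=p(i(w))+\rho(w)$, where for $w\in Y$
$$\rho(w)=\begin{cases}\mu(Y)&\text{if $Y$ is high},\\[2pt] \tilde F(w)\,(g_{j'}(w)-g)^2&\text{if $Y$ is active},\\[2pt] \tilde F(w)\,(g_{j'}(w)-g)^2+\gamma\,(i(w)-i(v))^2+y_v-p(i(v))&\text{otherwise.}\end{cases}$$
We claim that
$$\tfrac12\,y\ \le\ \tilde y\ \le\ 4M^2y.\tag{8}$$
Recall that $0\le p\le1$ and $2\le\gamma\le F$. The cases are as follows.

- On a high block, $y\le\tilde y\le y+1$.
- On the running line of the active block, $\tilde y=y$. The same holds at each exceptional point $v$.
- On $G\setminus\{v\}$ in the third case, $\gamma-1\le\tilde y\le(N^2+2)\gamma$.
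- Off $G$, we have $F-1\le\tilde y\le(2M^2+N^2+2)F$.

This proves (8). Hence $\tilde y$ has the same zeros as $y$, and the vectors $\tilde y$ form a $K/(8M^2)$-chain. Since $M$ does not depend on $K$, this parameter can be made arbitrarily large.

The functions $w\mapsto p(i(w))$ on $V'$ span a space of dimension at most $e$. On each block, $\rho$ lies in the span of
$$1,\quad i(w),\quad i(w)^2,\quad K^{\pm t_j(w)}g_{j'}(w)^r\qquad(1\le j\le250,\ \ 0\le r\le2),$$
where $j'$ ranges over the at most ten rounds in which the block serves. There are at most $3+2\cdot250\cdot21=10503$ such functions. So the new chain has rank at most
$$e+240\cdot10503<e+3\cdot10^6 .$$
It has $240MN$ elements, length $250MD$, and at most $s+240$ zeros in each vector. This proves Proposition 3 and completes the proof of Theorem 1. ∎

## References

[AZ] N. Amenta and G. M. Ziegler, Deformed products and maximal shadows of polytopes, *Contemp. Math.* 223 (1999), 57–90.

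[Ba] D. Barnette, An upper bound for the diameter of a polytope, *Discrete Math.* 10 (1974), 9–13.

[CW] Y. Chen and A. Wiebe, Non-realizability of 4091 topological prismatoids, arXiv:2611.38348 (2026).

[EHRR] F. Eisenbrand, N. Hähnle, A. Razborov and T. Rothvoß, Diameter of polyhedra: limits of abstraction, *Math. Oper. Res.* 35 (2010), 786–794.

[KK] G. Kalai and D. J. Kleitman, A quasi-polynomial bound for the diameter of graphs of polyhedra, *Bull. Amer. Math. Soc.* 26 (1992), 315–316.

[KW] V. Klee and D. W. Walkup, The $d$-step conjecture for polyhedra of dimension $d<6$, *Acta Math.* 117 (1967), 53–78.

[La] D. G. Larman, Paths on polytopes, *Proc. London Math. Soc.* 20 (1970), 161–178.

[LGY] T. Liu, D. Ge and Y. Ye, A curved-path refinement of the Kalai–Kleitman diameter bound, arXiv:2609.33434 (2026).

[MSW] B. Matschke, F. Santos and C. Weibel, The width of five-dimensional prismatoids, *Proc. London Math. Soc.* 110 (2015), 647–672.

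[S1] F. Santos, A counterexample to the Hirsch conjecture, *Ann. of Math.* 176 (2012), 383–412.

[S2] F. Santos, Recent progress on the combinatorial diameter of polytopes and simplicial complexes, *TOP* 21 (2013), 426–460.

[SST] F. Santos, T. Stephen and H. Thomas, Embedding a pair of graphs in a surface, and the width of 4-dimensional prismatoids, *Discrete Comput. Geom.* 47 (2012), 569–576.

[Sc] H. E. Scarf, The core of an $N$ person game, *Econometrica* 35 (1967), 50–69.
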